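\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\tr}{\textnormal{tr}}
\newcommand{\ric}{\textnormal{Ric}}
\newcommand{\diam}{\textnormal{diam}}
\newcommand{\vol}{\textnormal{Vol}}
\newcommand{\sR}{\textnormal{R}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\nbar}{\overline{\nabla}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\ve}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[The K\"ahler-Ricci flow on singular minimal models]{Diameter and scalar curvature estimates for the K\"ahler-Ricci flow on singular minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

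\begin{abstract}
Minimal models of dimension at least three are in general singular. We prove that the normalized K\"ahler-Ricci flow on any compact K\"ahler klt pair with semi-ample log canonical divisor has uniformly bounded scalar curvature and diameter from any positive time on. This removes the smoothness hypothesis from the estimates of Song-Tian and Jian-Song, with no condition on a resolution of singularities. We also show that on an arbitrary klt pair the scalar curvature of the weak K\"ahler-Ricci flow becomes bounded instantly. The main tool is a family of cut-off functions obtained as initial velocities of geodesics in the space of K\"ahler potentials.
\end{abstract}

\maketitle

\section{Introduction}

In the analytic minimal model program of Song-Tian \cite{ST1}, the K\"ahler-Ricci flow on a variety of nonnegative Kodaira dimension should reach a minimal model after finitely many surgeries and then exist forever. This last stage is described by the normalized flow
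\begin{equation}\label{krflow}
\frac{\partial \omega}{\partial t}=-\ric(\omega)-\omega,\qquad \omega|_{t=0}=\omega_0 .
\end{equation}

It is well understood when the minimal model $X$ is smooth and $K_X$ is semi-ample. The scalar curvature is uniformly bounded by Zhang \cite{Zh} and Song-Tian \cite{ST2}, and the diameter by Jian-Song. The two bounds together form \cite[Theorem 1.1]{JS}. The diameter bound was later extended to nef $K_X$ \cite{GPSS1, GT}. Moreover, the Ricci curvature is bounded away from the singular fibres \cite{HLT}, the flow converges to the canonical model in Gromov-Hausdorff topology \cite{LTZ}, and the scalar curvature converges uniformly \cite{ZZ}.

From dimension three on, however, a variety need not have any smooth minimal model. A weak K\"ahler-Ricci flow exists on varieties with log terminal singularities \cite{ST1, BG}. Its potentials are studied in \cite{EGZ2}, and the Sobolev inequality of \cite{GPSS2} is available for its metrics. Much less is known about its curvature. Song-Tian \cite{ST1} bound the scalar curvature at positive times when $X$ has a crepant resolution, and Edwards \cite{Ed} proves a uniform bound for conical flows on smooth varieties. A singular $\mathbb{Q}$-factorial terminal variety has no crepant resolution, so these results do not reach the singular models that the minimal model program produces. We treat all of them.

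Let $X$ be a connected normal compact K\"ahler space of dimension $n$, and let $D\geq 0$ be a $\mathbb{Q}$-divisor, possibly zero, such that $(X,D)$ is Kawamata log terminal (klt). We put
$$U=X_{\textnormal{reg}}\setminus \textnormal{supp}\, D .$$
An \emph{initial current} is a positive current $\omega_0=\omega_X+\ddbar\varphi_0$, where $\omega_X$ is a K\"ahler form on $X$ and $\varphi_0$ is continuous. The weak flow on $(X,D)$ is recalled in \S 2. For $t>0$ it is a smooth, in general incomplete, solution of (\ref{krflow}) on $U$. Our main result is the following.

\begin{theorem}\label{main1}
Let $(X,D)$ be a compact K\"ahler klt pair with $K_X+D$ semi-ample, and let $\omega(t)$, $t\in[0,\infty)$, be the normalized K\"ahler-Ricci flow on $(X,D)$ with any initial current $\omega_0$. For every $t_0>0$ there exists $C>0$ such that for all $t\geq t_0$,
\begin{equation}
\sup_U|\sR(t)|+\diam(U,\omega(t))\leq C .
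\end{equation}
Here $\sR(t)$ is the scalar curvature of $\omega(t)$, and distances are measured along paths in $U$.
\end{theorem}

For smooth $X$, smooth K\"ahler $\omega_0$ and $D=0$ this is \cite[Theorem 1.1]{JS}. We must take $t_0>0$ because the initial scalar curvature need not be bounded. The klt condition cannot be relaxed to log canonical: the hyperbolic metric on $\mathbb{P}^1$ minus three points is a stationary solution of infinite diameter. For projective pairs, the log abundance theorem of the recent preprint \cite{OAI} allows one to replace ``semi-ample'' by ``nef''. We do not use that result.

The new part of Theorem \ref{main1} is the scalar curvature bound, since the diameter bound follows quickly from \cite{GPSS2, GT}. The main difficulty is to show that $\sup_U \sR(t)$ is finite at all. This part needs no positivity of $K_X+D$, and so it also applies between surgeries.

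\begin{theorem}\label{main2}
Let $(X,D)$ be any compact K\"ahler klt pair, and let $\omega(t)$ be the normalized K\"ahler-Ricci flow on $(X,D)$ with any initial current. If the class $e^{-T}[\omega_0]+2\pi(1-e^{-T})c_1(K_X+D)$ is K\"ahler, then $\sR$ is bounded on $U\times[a,b]$ for all $0<a<b<T$.
\end{theorem}

On a resolution of $X$, divisors of positive discrepancy contribute a negative current to the Ricci curvature, and the Bochner formula is lost for the usual smooth approximations. For singular K\"ahler-Einstein metrics this obstacle is studied by Sz\'ekelyhidi \cite{Sz} and Guo-Song \cite{GS}, under hypotheses that provide better approximations.

We use instead that an exceptional divisor has zero volume in every class pulled back from $X$. This has two consequences. First, an upper bound for the volume form propagates along geodesics of K\"ahler potentials, and this bounds the Laplacian of the initial velocity from above. Second, imposing Lelong numbers of size $\lambda$ along the exceptional divisors costs only $O(\lambda^2)$ of the volume. Together they give cut-off functions whose Laplacian is at most $C/\lambda$ on a set of volume $C\lambda^2$ and is nonpositive elsewhere. This is just what is needed to remove singularities of subsolutions in $L^2$.

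The first step adapts the proofs of the convexity of the K-energy by Berman-Berndtsson \cite{BB} and Chen-Li-P\u{a}un \cite{CLP}. Related results in degenerate classes, including density bounds along geodesics, are in \cite{DL, PTT}. The second step uses envelopes as in Ross-Witt Nystr\"om \cite{RW}. The final maximum principle computation is a variant of that of \cite{ST2}, which goes back to Perelman.

The paper is organized as follows. In \S 2 we recall the weak flow and collect basic estimates. The cut-off functions are constructed in \S 3, and in \S 4 they are used to prove an integral Bochner inequality. In \S 5 we show that the maximum principle applies to the gradient of the Ricci potential and to the scalar curvature. The scalar curvature is bounded in \S 6 and the diameter in \S 7.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Basic estimates}

We write $\Delta=\tr_\omega\ddbar$, $\Box=\partial_t-\Delta$ and $\sR=\tr_\omega\ric(\omega)$. For a volume form $\mu$ we put $\ric(\mu)=-\ddbar\log\mu$. Standard facts of pluripotential theory can be found in \cite{GZ}. We fix a smooth convex function $\beta$ on $\mathbb{R}$ with
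$$\beta=0 \textnormal{ on } (-\infty,0],\qquad 0<\beta'\leq1\textnormal{ on }(0,\infty).$$
Note that $\beta(x)\leq x\beta'(x)$.

Let $Y\to X$ be a log resolution obtained by successive blow-ups, which is an isomorphism over $U$. We omit pullbacks from the notation. Write $Y\setminus U=\bigcup E_i$ and $K_Y=K_X+D+\sum a_iE_i$. Let $E$ be the union of the exceptional $E_i$, and let
$$M=Y\setminus E\supset U.$$
We have $a_i>-1$, and $a_i>0$ only if $E_i\subset E$. For every smooth $(1,1)$-form $\theta$ on $X$,
\begin{equation}\label{null}
\int_{E_i}\theta^{n-1}=0\qquad\textnormal{if } E_i\subset E .
\end{equation}

Let $s_i$ be a defining section of $E_i$. There are hermitian metrics with $|s_i|\leq 1$ and numbers $b_i>0$ with the following property. If
$$L=1-\sum_{E_i\subset E}b_i\log|s_i|^2$$
and $\Theta$ is the smooth form on $Y$ equal to $\ddbar L$ on $M$, then $\omega_Y=\omega_X-\Theta$ is a K\"ahler form on $Y$. For small $c>0$, the function $\sigma=c\sum_i\log|s_i|^2-L$ is negative, is $\omega_X$-psh, and tends to $-\infty$ along $Y\setminus U$.

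A smooth hermitian metric on $K_X+D$ with curvature $\chi$ determines a volume form $\Omega$ on $U$ with $\ric(\Omega)=-\chi$. For a smooth volume form $dV$ on $Y$,
$$\Omega=e^{\psi^+-\psi^-}dV,\qquad \psi^\pm=\sum_{\pm a_i>0}|a_i|\log|s_i|^2 .$$
Here $e^{-\psi^-}\in L^p(dV)$ for some $p>1$, and $\psi^+\geq-CL$. Put
$$\theta_t=e^{-t}\omega_X+(1-e^{-t})\chi .$$

In Theorem \ref{main1}, we let $\kappa$ be the Iitaka dimension of $K_X+D$, we let $\chi$ be the appropriate multiple of the pullback of a Fubini-Study form by the pluricanonical map, and $T<\infty$ is arbitrary. In Theorem \ref{main2}, we choose $\chi$ so that $\theta_T$ is K\"ahler and we set $\kappa=n$. In both cases $\theta_t$ is a K\"ahler form on $X$ for $t\in[0,T]$. The weak flow is $\omega=\theta_t+\ddbar\varphi$, where
\begin{equation}\label{maflow}
\dot\varphi=\log\frac{e^{(n-\kappa)t}(\theta_t+\ddbar\varphi)^n}{\Omega}-\varphi,\qquad \varphi(0)=\varphi_0.
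\end{equation}
Up to the usual change of the time variable, the following is proved in \cite{BG}, after \cite{ST1}.

\begin{lemma}\label{exist}
Equation (\ref{maflow}) has a unique bounded continuous solution on $U\times[0,T)$ which is smooth for $t>0$. It is the limit in $C^\infty_{\textnormal{loc}}(U\times(0,T))$ of uniformly bounded smooth solutions $\varphi_\ve$ on $Y$ of the equations in which $\omega_X$ is replaced by $\omega_X+\ve\omega_Y$ and $\Omega$ by $\Omega_\ve=e^{\psi_\ve^+-\psi_\ve^-}dV$. Here $\psi^\pm_\ve$ are smooth, decrease to $\psi^\pm$, and satisfy $\ddbar\psi_\ve^\pm\geq-C\omega_Y$.
\end{lemma}

The Ricci potential $u=\dot\varphi+\varphi$ satisfies on $U$
\begin{equation}\label{ueq}
\ddbar u=-\ric(\omega)-\chi,\qquad \dot u=-\sR-\kappa,\qquad \Box u=\tr_\omega\chi-\kappa .
\end{equation}
We also have $\Box\sR=|\ric|^2+\sR$ and $\partial_t\omega^n=-(\sR+n)\omega^n$. The next two lemmas are standard.

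\begin{lemma}\label{basic}
We have $\sR\geq-n-n/(e^t-1)$. For $[a,b]\subset(0,T)$ there is $C$ such that on $U\times[a,b]$,
$$|u|+|\dot\varphi|\leq C,\qquad \omega\geq e^{-CL}\omega_Y .$$
The first of these two estimates also holds for $\varphi_\ve$, uniformly in $\ve$.
\end{lemma}

\begin{proof}
We work with $\varphi_\ve$ and drop the index from $\varphi$, $u$ and $\omega$. Let $q=\tr_\omega\dot\omega=\dot u-(n-\kappa)$. From $\dot\omega+\omega=\chi+\ddbar u$ we get
$$\Box q=-q-|\dot\omega|^2\leq-q-q^2/n.$$
Hence $q\leq n/(e^t-1)$, and in the limit $q=-\sR-n$. Thus $\dot u$ is bounded above for $t\geq a/4$. Since $\partial_t(e^t\varphi)=e^tu$ and $\varphi$ is bounded, integration over short intervals before and after $t$ bounds $|u|$ on $[a/2,b]$.

The form $\Xi=C\omega_Y+\ddbar\psi_\ve^+$ is positive, and $\dot\omega\geq-\ric(\omega)-\omega-\Xi$ if $C$ is large. The parabolic Chern-Lu inequality gives $\Box\log\tr_\omega\omega_Y\leq C\tr_\omega\omega_Y+1+\tr_\omega\Xi$. That is,
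$$\Box(\log\tr_\omega\omega_Y+\psi_\ve^+)\leq C\tr_\omega\omega_Y+1 .$$
If $\theta_t\geq c\,\omega_X$, then $\Box(\varphi+cL)\geq c\,\tr_\omega\omega_Y-C$ on $M$. For large $B$, the maximum principle on $M\times[a/2,b]$ therefore bounds
$$(t-a/2)(\log\tr_\omega\omega_Y+\psi_\ve^+)-B(\varphi+cL)$$
from above. We conclude using $\psi_\ve^+\geq-CL$.
\end{proof}

\begin{lemma}\label{c0}
In the setting of Theorem \ref{main1}, $u$ is bounded on $U\times[a,\infty)$ for every $a>0$.
\end{lemma}

\begin{proof}
A holomorphic $n$-form on a local ambient space restricts to $X$, and a power of it is a holomorphic section of a multiple of $K_X+D$. Hence $\omega_X^n\leq C\Omega$. As $\chi$ has generic rank $\kappa$, we get $\theta_t^n\leq Ce^{-(n-\kappa)t}\Omega$, and $V_t=\int_Y\theta_t^n$ is comparable to $e^{-(n-\kappa)t}$.

Let $0<\delta\leq e^{-b}$. If $\varphi+\delta\sigma$ attains its maximum over $U\times[a,b]$ at a time $t>a$, then at that point $\dot\varphi\geq0$ and $\omega\leq2\theta_t$, so $\varphi\leq C$ there. Letting $\delta\to0$ and $b\to\infty$ gives $\varphi\leq C$. From $\ddot\varphi+\dot\varphi=\dot u\leq C$ we get $\dot\varphi\leq C$. Hence $V_t^{-1}\omega^n\leq C\Omega$.

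Since $0\leq\theta_t\leq C\omega_Y$ and $\Omega$ has $L^p$ density, the uniform Ko\l odziej estimate \cite{DP, DGG} bounds the oscillation of $\varphi(t)$ independently of $t$. Also $\int e^u\Omega\geq c$ and $\dot\varphi\leq C$ give $\sup\varphi(t)\geq-C$. So $\varphi$ is bounded, and then so is $u$, as in Lemma \ref{basic}.
\end{proof}

Now let $\theta\geq c\,\omega_X$ be any K\"ahler form on $X$. Let $\omega=\theta+\ddbar\varphi$ be a smooth K\"ahler metric on $U$ with $|\varphi|\leq C_0$. We denote by $W^{1,2}$ the space of functions $w$ on $U$ such that $w$ and $dw$ are in $L^2(\omega)$. The function $\varsigma=c\sigma-\varphi-C_0$ is negative and satisfies $\Delta\varsigma\geq-n$. Put
\begin{equation}\label{eta}
\eta_j=\beta(1+\varsigma/j)/\beta(1)\in C^\infty_c(U).
\end{equation}
Then $0\leq\eta_j\leq1$ and $\eta_j\to1$. By convexity of $\beta$ and integration by parts,
\begin{equation}\label{etaest}
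\Delta\eta_j\geq-\frac Cj,\qquad \int_U\left(|\Delta\eta_j|+|\nabla\eta_j|^2\right)\omega^n\leq\frac Cj .
\end{equation}

\begin{lemma}\label{hardy}
The space $C_c^\infty(U)$ is dense in $W^{1,2}$. If $v$ is smooth on $U$ with $|v|\leq B$ and $\Delta v\geq-B$, then for all $w\in W^{1,2}$,
$$\int_U|w|^2|\nabla v|^2\omega^n\leq C(B)\|w\|^2_{W^{1,2}}.$$
In particular $v\in W^{1,2}$. Moreover, $\int_U|w|^2|\nabla\eta_j|^2\omega^n\to0$ for all $w\in W^{1,2}$.
\end{lemma}

\begin{proof}
For the density, truncate $w$, multiply by $\eta_j$ and mollify. For real $w\in C_c^\infty(U)$, multiply $\Delta v\geq-B$ by $w^2(v+B)$ and integrate to get
$$\int w^2|\nabla v|^2\omega^n\leq\int\left(2B^2w^2+4B|w||\nabla w||\nabla v|\right)\omega^n.$$
This gives the inequality, which extends to $W^{1,2}$ by Fatou's lemma. The last assertion holds for bounded $w$ by (\ref{etaest}). It follows in general from the inequality with $v=\eta_j$.
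\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Cut-off functions from geodesics}

The Laplacians of the functions (\ref{eta}) are bounded from below. In this section we construct cut-off functions with a good bound from above. We fix a K\"ahler form $\theta$ on $X$, a number $k>0$ and a volume form $\mu=e^{\psi^+-\psi}dV$ such that
\begin{equation}\label{adm}
\left\{
\begin{array}{l}
\psi \textnormal{ is quasi-psh on } Y \textnormal{ and smooth on } M,\\
e^{-\psi}\in L^p(dV)\textnormal{ for some } p>1,\\
\ric(\mu)\geq-k\theta\textnormal{ on } M.
\end{array}\right.
\end{equation}

Let $\Sigma=\{\zeta\in\mathbb{C}/\sqrt{-1}\,\mathbb{Z}: 0\leq s\leq1\}$, where $s=\zeta+\bar\zeta$. The geodesic $\phi_s$ joining two bounded $\theta$-psh functions $\phi_0,\phi_1$ is the upper envelope of the $\theta$-psh functions on $Y\times\Sigma$ with boundary values at most $\phi_0$ and $\phi_1$. It takes these boundary values, is convex in $s$, and satisfies $|\partial_s\phi_s|\leq\|\phi_1-\phi_0\|_{L^\infty}$ (see \cite[\S 2.2]{Be}).

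\begin{proposition}\label{geod}
If the inequality $(\theta+\ddbar\phi_s)^n\leq e^{k\phi_s}\mu$ holds for $s=0$ and $s=1$, then it holds for all $s\in[0,1]$.
\end{proposition}

\begin{proof}
For $0\leq\ve\leq 1$ let $\theta^\ve=\theta+\ve\omega_Y$. For a bounded $\theta^\ve$-psh function $\phi$ with $(\theta^\ve+\ddbar\phi)^n=\varrho\mu$, put
$$\cS_\ve(\phi)=\int_Y\beta(\log\varrho-k\phi)\,\varrho\,\mu .$$
Put $\cS_\ve(\phi)=\infty$ if the Monge-Amp\`ere measure is not absolutely continuous. We must show that $\cS_0(\phi_s)=0$.

The integrand is convex and superlinear in $\varrho$, and it is Lipschitz in $\phi$ with constant $k\varrho$. Hence $\cS$ is lower semicontinuous along uniformly bounded sequences of potentials which converge almost everywhere and whose Monge-Amp\`ere measures converge weakly.

\medskip
\noindent{\it Step 1.} Let $\ve>0$, and suppose in this step that $\phi_0,\phi_1$ are arbitrary smooth K\"ahler potentials for $\theta^\ve$. We claim that their geodesic with respect to $\theta^\ve$ satisfies
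\begin{equation}\label{almost}
\cS_\ve(\phi_s)\leq\cS_\ve(\phi_0)+\cS_\ve(\phi_1)+C\ve\|\phi_1-\phi_0\|_{L^\infty},
\end{equation}
with $C$ independent of $\ve,\phi_0,\phi_1$.

By Chen \cite{Ch}, for small $\delta>0$ there is a smooth K\"ahler metric $\cG=\theta^\ve+\ddbar\Phi$ on $Y\times\Sigma$ such that $\Phi$ is independent of $\textnormal{Im}\,\zeta$, has boundary values $\phi_0,\phi_1$, and
$$\cG^{n+1}=(n+1)\,\delta\, dV\wedge\sqrt{-1}d\zeta\wedge d\bar\zeta .$$
The forms $\cG$ are bounded independently of $\delta$, and $\Phi$ converges in $C^1$ to the geodesic as $\delta\to0$. Let $\omega_s$ be the restriction of $\cG$ to a slice, and write $\omega_s^n=e^FdV$. The function $\mathfrak{c}=|d\zeta|_\cG^{-2}$ is bounded independently of $\delta$, and the equation says that $\mathfrak{c}=\delta e^{-F}$.

Let $v$ be a unit $(1,0)$-vector orthogonal to the slices. Since $\ric(\cG)=\ric(dV)$, the Bochner formula for the holomorphic form $d\zeta$ gives
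$$\Delta_\cG F=\Delta_\cG\log|d\zeta|^2_\cG\geq\ric(dV)(v,\bar v)=\tr_\cG\ric(dV)-\tr_{\omega_s}\ric(dV).$$
Let $g=\log(\omega_s^n/\mu)-k\Phi=F+\psi-\psi^+-k\Phi$. By (\ref{adm}), on $M\times\Sigma$,
\begin{align*}
\Delta_\cG\, g&\geq\tr_\cG\left(\ric(\mu)+k\theta^\ve\right)-k(n+1)-\tr_{\omega_s}\ric(dV)\\
&\geq-C(1+\tr_{\omega_s}\omega_Y).
\end{align*}
As $\omega_s$ is bounded, it follows that on $M\times\Sigma$,
\begin{equation}\label{acpart}
\ddbar\beta(g)\wedge\cG^n\geq-C'\beta'(g)\,\mathfrak{c}\;dV\wedge\sqrt{-1}d\zeta\wedge d\bar\zeta ,
\end{equation}
with $C'$ independent of $\delta$. Where $\beta'(g)\neq0$ we have $\mathfrak{c}\leq\delta e^{\psi-\psi^+-k\Phi}$. By dominated convergence, the mass of the right side of (\ref{acpart}) tends to $0$ with $\delta$.

We next consider $E\times\Sigma$. The function $(x,y)\mapsto\beta(x-y)+y$ is convex, and its partial derivatives are nonnegative with sum one. Taking $x=F+\psi-k\Phi$ and $y=\psi^+$, we see that $\beta(g)+\psi^+$ is quasi-psh. By the Poincar\'e-Lelong formula, the part of the measure $\ddbar\beta(g)\wedge\cG^n$ carried by $E\times\Sigma$ is therefore at least $-2\pi\sum_{a_i>0}a_i[E_i\times\Sigma]\wedge\cG^n$. These $E_i$ are exceptional, so Stokes' theorem and (\ref{null}) give
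$$\int_{E_i\times\Sigma}\cG^n=c_n\left[\int_{E_i}\partial_s\Phi\;\omega_s^{n-1}\right]_{s=0}^{s=1}\leq C\ve\|\partial_s\Phi\|_{L^\infty},$$
where $c_n$ is a dimensional constant.

The pushforward of $\beta(g)\cG^n$ to $\Sigma$ is the continuous function $s\mapsto\cS_\ve(\Phi_s)$. We have shown that the negative part of its second derivative has mass at most $C\ve\|\phi_1-\phi_0\|_{L^\infty}+o(1)$ as $\delta\to0$. Lower semicontinuity now gives (\ref{almost}).

\medskip
\noindent{\it Step 2.} We return to the given $\phi_0,\phi_1$. The measures $\nu_i=e^{-\phi_i}(\theta+\ddbar\phi_i)^n$, $i=0,1$, have $L^p$ densities. Let $\phi_{i,\ve}$ be the bounded solution of
$$(\theta^\ve+\ddbar\phi_{i,\ve})^n=e^{\phi_{i,\ve}}\nu_i .$$
For fixed $\ve>0$, approximate $\nu_i$ in $L^p$ by smooth volume forms. The corresponding solutions are smooth and converge uniformly to $\phi_{i,\ve}$ \cite{GLZ}, so their geodesics converge uniformly. The values of $\cS_\ve$ at the endpoints converge too. Indeed, if $\varrho'$ denotes the Monge-Amp\`ere density with respect to $dV$, the integrands are bounded by the uniformly integrable functions $\varrho'(\log^+\varrho'+|\psi^+|+C)$. Hence (\ref{almost}) holds for the geodesic $\phi_{s,\ve}$ joining $\phi_{0,\ve}$ to $\phi_{1,\ve}$.

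By the comparison principle and uniqueness \cite{EGZ1}, $\phi_{i,\ve}$ decreases to $\phi_i$ as $\ve\downarrow0$. Consequently $\phi_{s,\ve}$ decreases to $\phi_s$, and the Monge-Amp\`ere measures converge weakly. The hypothesis gives $\cS_\ve(\phi_{i,\ve})\leq C\int(\phi_{i,\ve}-\phi_i)\mu\to0$. Letting $\ve\to0$ in (\ref{almost}), we obtain $\cS_0(\phi_s)=0$.
\end{proof}

For the rest of this section, $\omega=\theta+\ddbar\phi_0$ is a smooth K\"ahler metric on $M$ such that $\phi_0$ is bounded and
\begin{equation}\label{model}
\omega^n=e^{k\phi_0}\mu,\qquad \omega\geq e^{-CL}\omega_Y .
\end{equation}

\begin{proposition}\label{cutoff}
There exists $C>0$ with the following property. For every small $\lambda>0$ there are a compact set $K\subset M$ and a compactly supported Borel function $\eta:M\to[0,1]$, equal to $1$ on $K$, such that
$$\int_{M\setminus K}\omega^n\leq C\lambda^2,\qquad \Delta\eta\leq\frac C\lambda\,\mathbf{1}_{M\setminus K}.$$
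The second inequality holds in the sense of distributions on $M$.
\end{proposition}

\begin{proof}
We use a standard property of envelopes. Let $\alpha$ be a closed semipositive big form on $Y$, and let $o$ be smooth and bounded below on $M$. The largest $\alpha$-psh function $P$ with $P\leq o$ on $M$ is bounded. If $\omega'\geq0$ is a smooth closed form on $M$ with $\alpha+\omega'+\ddbar o\geq0$, then
\begin{equation}\label{env}
(\alpha+\ddbar P)^n\leq\mathbf{1}_{M\cap\{P=o\}}\,(\alpha+\omega'+\ddbar o)^n .
\end{equation}
Indeed, the left side is carried by the contact set by balayage. On that set one applies the local inequality $\mathbf{1}_{\{w_1=w_2\}}(\ddbar w_1)^n\leq(\ddbar w_2)^n$ for bounded psh functions $w_1\leq w_2$. In what follows, $C$ is independent of $\lambda$ and $\Lambda$.

\medskip
\noindent{\it Step 1.} For small $\lambda$ the form $\theta-\lambda\Theta$ is K\"ahler on $Y$. Let $P$ be the largest $(\theta-\lambda\Theta)$-psh function below $\phi_0+\lambda L$, and let $K$ be the contact set. It is a compact subset of $M$. By (\ref{env}) with $\omega'=0$ and by (\ref{null}),
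$$\int_K\omega^n\geq\int_Y(\theta-\lambda\Theta)^n\geq\int_Y\theta^n-C\lambda^2 .$$
This is the volume estimate.

The function $\rho=P-\lambda L$ is $\theta$-psh, and $\rho\leq\phi_0$ with equality on $K$. Choose $\Lambda\geq1$ so large that, with $\ell=\lambda\Lambda/2$, we have $\rho+\ell\leq\phi_0$ on $\{L\geq\Lambda\}$. Fix a smooth $\gamma:\mathbb{R}\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\phi_1$ be the largest $\theta$-psh function below $\phi_0+\ell\gamma(L-\Lambda)$. Then $\phi_1\geq\max(\phi_0,\rho+\ell)$.

By (\ref{model}), $|\ddbar\,\ell\gamma(L-\Lambda)|_\omega\leq e^{C\Lambda}$. So (\ref{env}) gives
$$(\theta+\ddbar\phi_1)^n\leq e^{C\Lambda}\omega^n\leq e^{k\phi_1+C\Lambda}\mu .$$
Let $\phi_s$ be the geodesic from $\phi_0$ to $\phi_1$, and let $\omega_s=\theta+\ddbar\phi_s$. By its definition and by convexity,
\begin{equation}\label{squeeze}
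\max(\phi_0,\rho+s\ell)\leq\phi_s\leq\phi_0+s\ell\gamma(L-\Lambda).
\end{equation}
Proposition \ref{geod}, applied to the geodesic $\phi_s+sC\Lambda/k$, and (\ref{squeeze}) yield
\begin{equation}\label{dens}
\omega_s^n\leq e^{C\Lambda s}\omega^n .
\end{equation}
As $s\downarrow0$, the functions $H_s=(\phi_s-\phi_0)/(s\ell)$ decrease to a function $H$. By (\ref{squeeze}), $0\leq H\leq1$, $H=1$ on $K$, and $H=0$ on $\{L\geq\Lambda+1\}$.

\medskip
\noindent{\it Step 2.} We differentiate (\ref{dens}) at $s=0$. Fix $0\leq\xi\in C_c^\infty(M)$ and $0\leq l\leq n-1$. We claim that as $s\to0$,
\begin{equation}\label{tv}
\ddbar\xi\wedge\omega_s^l\wedge\omega^{n-1-l}\longrightarrow\ddbar\xi\wedge\omega^{n-1}\quad\textnormal{in total variation}.
\end{equation}
Write $\omega_s^n=\varrho_s\omega^n$. The total masses agree, so (\ref{dens}) implies $\varrho_s\to1$ in $L^1(\omega^n)$. For small $\tau\geq 0$ the form $\alpha_\tau=\omega+\tau\ddbar\xi$ is positive. The inequality for mixed Monge-Amp\`ere measures \cite{Di} gives
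$$\alpha_\tau\wedge\omega_s^l\wedge\omega^{n-1-l}\geq\varrho_s^{l/n}\Big(\frac{\alpha_\tau^n}{\omega^n}\Big)^{1/n}\omega^n\geq\varrho_s^{l/n}\left(\alpha_\tau\wedge\omega^{n-1}-C_\xi\tau^2\omega^n\right).$$
The left side has the same mass as $\alpha_\tau\wedge\omega^{n-1}$. Hence their difference has total variation at most $C'_\xi\tau^2+o(1)$ as $s\to0$. Subtract the case $\tau=0$, divide by $\tau$, and let first $s$ and then $\tau$ tend to zero. This proves (\ref{tv}).

Integration by parts and (\ref{dens}) give
$$\sum_{l=0}^{n-1}\int H_s\,\ddbar\xi\wedge\omega_s^l\wedge\omega^{n-1-l}=\frac1{s\ell}\int\xi\,(\omega_s^n-\omega^n)\leq\frac{e^{C\Lambda s}-1}{s\ell}\int\xi\,\omega^n .$$
By (\ref{tv}) and bounded convergence, the left side tends to $\int H\Delta\xi\,\omega^n$. Thus $\Delta H\leq C\Lambda/\ell=2C/\lambda$. As $H$ is bounded, it lies in $W^{1,2}_{\textnormal{loc}}(M)$, and $\eta=1-(1-H)^2$ satisfies $\Delta\eta\leq4C(1-H)/\lambda$. This function has the required properties.
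\end{proof}

\begin{corollary}\label{liouville}
If $Z\in L^2(\omega^n)$ is smooth on $M$ and $\Delta Z\geq Z$, then $Z\leq0$.
\end{corollary}

\begin{proof}
The function $Q=\beta(Z)\geq0$ is in $L^2$ and satisfies $\Delta Q\geq Q$. By Proposition \ref{cutoff} and the Cauchy-Schwarz inequality,
$$\int_KQ\,\omega^n\leq\int_M\eta\,\Delta Q\,\omega^n\leq\frac C\lambda\int_{M\setminus K}Q\,\omega^n\leq C\Big(\int_{M\setminus K}Q^2\omega^n\Big)^{1/2}.$$
Letting $\lambda\to0$ gives $Q=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Bochner inequality}

No lower Ricci bound is known along the flow, so \S 3 does not apply to it directly. We now derive an inequality which passes to limits in which only the volume form is controlled. Fix $B>0$ such that $\chi\leq B\omega_X$ and $\ric(dV)\geq-B\omega_Y$.

\begin{proposition}\label{bochner}
Let $\theta$ be a K\"ahler form on $X$, and let $A$ satisfy $A\theta\geq B\omega_X$. Let $\omega=\theta+\ddbar\varphi$ be a smooth K\"ahler metric on $U$ with
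$$\omega^n=e^{A\varphi+f}\Omega,$$
where $\varphi$ and $f$ are bounded. Put $\Delta_fh=\Delta h-g^{i\bar j}f_ih_{\bar j}$. Then every smooth complex-valued $h\in W^{1,2}$ satisfies
\begin{equation}\label{bk}
\int_U|\nbar\,\nbar h|^2e^{-f}\omega^n\leq(1+A)\int_U|h-\Delta_fh|^2e^{-f}\omega^n .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{hardy} and Stokes' theorem, $\int|\partial h|^2\omega^n=\int|\dbar h|^2\omega^n$ on $W^{1,2}$. So $\int(|\dbar h|^2+|h|^2)e^{-f}\omega^n$ is equivalent to $\|h\|^2_{W^{1,2}}$, with constants depending only on $\sup|f|$. Therefore, for each $y\in L^2$ the equation $h-\Delta_fh=y$ has a unique solution $h\in W^{1,2}$, which depends continuously on $y$. By lower semicontinuity, it suffices to prove (\ref{bk}) when $y\in C_c^\infty(U)$.

\medskip
\noindent{\it Step 1.} We approximate $\omega$ by metrics as in \S 3. With $\widetilde{\max}$ a regularized maximum, put
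$$\psi_j=\widetilde{\max}(\psi^-,\ \psi^+-BL-j),\qquad \Omega_j=e^{\psi^+-\psi_j}dV .$$
The function $\psi_j$ is quasi-psh on $Y$ and smooth on $M$, and $\Omega_j\leq\Omega$. Both $\ric(\Omega)$ and $\ric(e^{BL}dV)$ are at least $-B\omega_X$ on $U$, so $\ric(\Omega_j)\geq-A\theta$ on $M$. Choose $f_j\in C_c^\infty(U)$ with $|f_j|\leq|f|$, equal to $f$ on compact sets exhausting $U$. By \cite{EGZ1} there is a bounded $\theta$-psh function $\varphi_j$ such that $\omega_j=\theta+\ddbar\varphi_j$ solves
$$\omega_j^n=e^{A\varphi_j+f_j}\Omega_j .$$
By P\u{a}un's Laplacian estimate (\cite{Pa}, in the form proved in \cite[Appendix B]{BBEGZ}), $\varphi_j$ is smooth on $M$ and $\omega_j\leq e^{C_jL-\psi_j}\omega_Y$. Since $|\psi_j|+|\psi^+|\leq C_jL$, the equation then gives $\omega_j\geq e^{-C_j'L}\omega_Y$.

On $M$ we have
\begin{equation}\label{ricj}
\ric(e^{-f_j}\omega_j^n)=\ric(\Omega_j)+A\theta-A\omega_j\geq-A\omega_j .
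\end{equation}
As $f_j$ has compact support, $\ric(\omega_j)\geq-k_j\omega_j$ for some $k_j\geq A$. Thus (\ref{adm}) and (\ref{model}) hold for $\omega_j$, with $k=k_j$, $\mu=e^{-k_j\varphi_j}\omega_j^n$ and $\psi=\psi_j+(k_j-A)\varphi_j-f_j$.

The densities of $e^{f_j}\Omega_j$ converge in $L^p$ to that of $e^f\Omega$, so $\varphi_j\to\varphi$ uniformly by the stability theorem of \cite{GLZ}. On a fixed compact subset of $U$ and for large $j$, the difference $z=\varphi_j-\varphi$ solves
$$(\omega+\ddbar z)^n=e^{Az}\omega^n .$$
This equation is smooth and uniformly elliptic near its solution $z=0$. By Savin's theorem \cite[Theorem 1.1]{Sa}, solutions which are sufficiently small in $L^\infty$ obey interior $C^{2,\alpha}$ bounds. With the Schauder estimates, we get $\omega_j\to\omega$ in $C^\infty_{\textnormal{loc}}(U)$.

\medskip
\noindent{\it Step 2.} We prove (\ref{bk}) for $(\omega_j,f_j)$. All operators in this step refer to $\omega_j$. By Lemma \ref{hardy}, $W^{1,2}$ is the same space on $U$ and on $M$. The solution $h_j\in W^{1,2}$ of $h_j-\Delta_{f_j}h_j=y$ is therefore smooth on $M$, and $\Delta h_j=h_j$ outside a compact set.

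By the Bochner formula and Kato's inequality, $G=(1+|dh_j|^2)^{1/2}\in L^2$ satisfies $\Delta G\geq-C_jG$ on $M$. Let $w\in W^{1,2}$ solve $w-\Delta w=(C_j+1)G$. Then $\Delta(G-w)\geq G-w$, and Corollary \ref{liouville} gives $G\leq w$. For the functions (\ref{eta}) associated with $\omega_j$, Lemma \ref{hardy} now shows that
\begin{equation}\label{noerror}
\lim_{i\to\infty}\int|dh_j|^2|\nabla\eta_i|^2\omega_j^n=0 .
\end{equation}

Take norms and adjoints with respect to $e^{-f_j}\omega_j^n$. By (\ref{ricj}), the Bochner-Kodaira identity gives
$$\|\nbar\alpha\|^2\leq\|\dbar\alpha\|^2+\|\dbar^*\alpha\|^2+A\|\alpha\|^2$$
for compactly supported $(0,1)$-forms $\alpha$. Take $\alpha=\eta_i\dbar h_j$ and let $i\to\infty$. By (\ref{noerror}),
\begin{equation}\label{bkj}
\|\nbar\,\nbar h_j\|^2\leq\|\Delta_{f_j}h_j\|^2+A\|\dbar h_j\|^2\leq(1+A)\|y\|^2 .
\end{equation}
The last inequality holds because $\|y\|^2=\|h_j\|^2+2\|\dbar h_j\|^2+\|\Delta_{f_j}h_j\|^2$.

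\medskip
\noindent{\it Step 3.} Since $\sup|f_j|\leq\sup|f|$, the norms $\|h_j\|_{W^{1,2}(\omega_j)}$ are bounded independently of $j$. By interior estimates, a subsequence of $h_j$ converges in $C^\infty_{\textnormal{loc}}(U)$. The limit lies in $W^{1,2}(\omega)$ by Fatou's lemma and solves the same equation as $h$, so it equals $h$. Fatou's lemma applied to (\ref{bkj}) gives (\ref{bk}).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Estimates for Ricci potentials}

We return to the flow. Fix $[a,b]\subset(0,T)$. Constants in this section may depend on this interval. The symbol $\iint$ denotes integration over $U\times[a,b]$ against $\omega^ndt$. We define $\eta_j$ by (\ref{eta}) with $\varphi=\varphi(t)$ and with $c,C_0$ independent of $t$. Then (\ref{etaest}) holds uniformly in $t$, and $|\dot\eta_j|\leq C/j$ by Lemma \ref{basic}.

\begin{definition}
A function $P\geq0$ on $U\times[a,b]$ has no flux if $\iint P<\infty$ and $\iint P\,|\Delta\eta_j|\to0$ as $j\to\infty$.
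\end{definition}

Constants have no flux. Since $|\Delta\eta_j|\leq\Delta\eta_j+C/j$, an integrable $P\geq0$ has no flux as soon as
\begin{equation}\label{crit}
\iint P\,\Delta\eta_j\longrightarrow0 .
\end{equation}

\begin{lemma}\label{mp}
Let $Z$ be smooth on $U\times[a,b]$ and bounded above by a function with no flux. Let $C_1\geq0$. If $\Box Z\leq C_1$ and $Z(\cdot,a)\leq C_1$, then $Z\leq C_1(1+t-a)$.
\end{lemma}

\begin{proof}
The function $Q=\beta(Z-C_1(1+t-a))$ has no flux, vanishes at $t=a$, and satisfies $\Box Q\leq0$. As $\sR$ is bounded below,
$$\frac d{dt}\int\eta_jQ\,\omega^n\leq\int Q(\Delta\eta_j+\dot\eta_j)\,\omega^n+C\int\eta_jQ\,\omega^n .$$
Apply Gronwall's lemma and let $j\to\infty$ to get $Q=0$.
\end{proof}

Let $\alpha$ be either a K\"ahler form on $X$ or the form $\chi$ of Theorem \ref{main1}. In both cases $\alpha$ is locally pulled back from an ambient K\"ahler metric of bounded curvature. The parabolic Schwarz computation on $U$ gives
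\begin{equation}\label{chernlu}
\Box\log(1+\tr_\omega\alpha)\leq C_\alpha\tr_\omega\alpha+1,
\end{equation}
where $C_\alpha$ depends only on $\alpha$. An elliptic counterpart of the next lemma is studied in \cite{CC}.

\begin{lemma}\label{schwarz}
The function $\tr_\omega\omega_X$ is bounded on $U\times[a,b]$.
\end{lemma}

\begin{proof}
The function $L$ has no flux. Indeed, it is integrable, $|\Theta|\leq C$ with respect to $\omega_Y$, and (\ref{null}) gives
$$\int L\,\Delta\eta_j\,\omega^n=n\int\eta_j\,\Theta\wedge\omega^{n-1}\longrightarrow n\int_Y\Theta\wedge\theta_t^{n-1}=0,$$
boundedly in $t$. We have $\Box\varphi\geq c\,\tr_\omega\omega_X-C$. By (\ref{chernlu}), for large $N$ the function
$$Z=(t-a)\log(1+\tr_\omega\omega_X)-N\varphi$$
satisfies $\Box Z\leq C$. By Lemma \ref{basic}, $Z\leq CL$, so Lemma \ref{mp} bounds $Z$ from above. We apply this with $a/2$ in place of $a$.
\end{proof}

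In particular, $|\chi|_\omega$ and $|\ddbar\varphi|_\omega$ are bounded. Fix $C_2\geq n$ such that $S=\sR+C_2\geq1$ on $U\times[a,b]$.

\begin{lemma}\label{l2}
We have $\sup_{t\in[a,b]}\int_US\,\omega^n<\infty$ and $\iint|\ric|^2<\infty$.
\end{lemma}

\begin{proof}
By (\ref{ueq}), $S\leq C-\Delta u$. Hence $\int\eta_jS\,\omega^n\leq C-\int u\,\Delta\eta_j\,\omega^n\leq C$, which gives the first bound.

Let $\Gamma(x)=\beta(e^x-\frac12e^{-\sup u})$. This function is convex and satisfies $0\leq\Gamma\leq\Gamma'$. The functions $W_j=\Gamma(\varsigma/j-u)$ are uniformly bounded, have compact support in $U$, and converge to $\Gamma(-u)\geq c>0$. By (\ref{ueq}), with $\Gamma'$ evaluated at $\varsigma/j-u$,
$$(\partial_t+\Delta-\sR-n)W_j\geq(2\sR-C)\Gamma'-S\,\Gamma'\geq-C .$$
Since $\Box S=|\ric|^2+\sR$, we obtain
$$\frac d{dt}\int SW_j\,\omega^n\geq\int W_j|\ric|^2\omega^n-C\int S\,\omega^n .$$
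Integrate over $[a,b]$ and let $j\to\infty$.
\end{proof}

\begin{proposition}\label{flux}
The functions $|\nabla u|^2$ and $S$ have no flux.
\end{proposition}

\begin{proof}
Choose $A$ with $A\theta_t\geq B\omega_X$ on $[a,b]$. Then $\omega^n=e^{A\varphi+f}\Omega$, where
$$f=f_A=u-(n-\kappa)t-A\varphi .$$
The function $f$ is bounded, $|\ddbar f+\ric|\leq C$, and $\Delta f\leq C$. By Lemma \ref{hardy}, $f$ and $e^f$ are bounded in $W^{1,2}$. Since $\Delta_fe^f=e^f\Delta f$, Proposition \ref{bochner} with $h=e^f$ and Lemma \ref{l2} give
$$\iint|\nabla\nabla e^f|^2\leq C\iint(1+\sR^2)<\infty .$$
In a unitary frame,
$$\nabla_i\left(e^f|\nabla f|^2\right)=(\nabla_i\nabla_le^f)f_{\bar l}+e^ff_{i\bar l}f_l .$$
Hence $w_A=(1+e^f|\nabla f|^2)^{1/2}$ satisfies $|\nabla w_A|\leq C(|\nabla\nabla e^f|+|\ric|+1)$.

The same holds with $2A$ in place of $A$, and $\nabla u=2\nabla f_A-\nabla f_{2A}$. So $w=w_A+w_{2A}$ satisfies
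$$|\nabla u|\leq Cw,\qquad \int_a^b\|w\|_{W^{1,2}}^2\,dt<\infty .$$
By Lemma \ref{hardy} and dominated convergence in $t$,
\begin{equation}\label{weta}
\iint w^2|\nabla\eta_j|^2\longrightarrow0 .
\end{equation}
Therefore $|\iint w^2\Delta\eta_j|\leq2\iint w|\nabla w||\nabla\eta_j|\to0$. By (\ref{crit}), $w^2$ has no flux, and so neither does $|\nabla u|^2$.

To treat $S$, let $I_j(t)=\int u\,\Delta\eta_j\,\omega^n$. This tends to $0$ uniformly by (\ref{etaest}). Since $\dot\omega=-\ric-\omega$ is closed,
$$I_j'=\int\left(\dot u\,\Delta\eta_j+\dot\eta_j\,\Delta u\right)\omega^n-n(n-1)\int\sqrt{-1}\partial u\wedge\dbar\eta_j\wedge\dot\omega\wedge\omega^{n-2}.$$
The last term is absent if $n=1$. Integrate over $[a,b]$. The term containing $\dot\eta_j$ tends to $0$ because $|\Delta u|\leq CS$. The last term tends to $0$ by (\ref{weta}), Lemma \ref{l2} and the Cauchy-Schwarz inequality. Thus $\iint\dot u\,\Delta\eta_j\to0$. As $S+\dot u$ is constant, $S$ satisfies (\ref{crit}).
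\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Scalar curvature estimates}

The constants of \S 5 do not appear in the conclusion of Lemma \ref{mp}. We can therefore prove estimates which are uniform in time.

Write $\chi=\alpha_1-\alpha_2$. In Theorem \ref{main1} we take $\alpha_2=0$, and in Theorem \ref{main2} we take $\alpha_1,\alpha_2$ to be K\"ahler forms on $X$. Let $\mathcal{T}=\tr_\omega(\alpha_1+\alpha_2)$.

\begin{proposition}\label{scalar}
Let $0<\tau\leq1/2$ and $[a,a+2\tau]\subset(0,T)$. Suppose that $|u|+\mathcal{T}\leq N$ on $U\times[a,a+2\tau]$. Then at time $a+2\tau$,
$$|\nabla u|^2+\sR\leq C(n,N,\tau,\alpha_1,\alpha_2).$$
\end{proposition}

\begin{proof}
All constants in this proof depend only on the listed quantities. From (\ref{chernlu}) and (\ref{ueq}) we obtain the usual inequalities on $U$:
\begin{align*}
\Box\mathcal{T}&\leq C-c|\nabla\tr_\omega\chi|^2,\\
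\Box u^2&\leq C-2|\nabla u|^2,\\
\Box|\nabla u|^2&\leq2|\nabla u|^2+|\nabla\tr_\omega\chi|^2-|\nabla\nbar u|^2 .
\end{align*}
For large $C_3$, the function
$$Z_1=(t-a)|\nabla u|^2+2u^2+C_3\mathcal{T}$$
satisfies $\Box Z_1\leq C$ and $Z_1(\cdot,a)\leq C$. By Proposition \ref{flux}, Lemma \ref{mp} applies. Hence $|\nabla u|^2\leq C$ on $[a+\tau,a+2\tau]$.

On this second interval put
$$Z_2=(t-a-\tau)\sR+4|\nabla u|^2+C_3\mathcal{T} .$$
Since $|\ric|\leq|\nabla\nbar u|+C$,
$$\Box Z_2\leq2|\sR|+|\ric|^2-4|\nabla\nbar u|^2+C\leq C .$$
Proposition \ref{flux} and Lemma \ref{mp} give $Z_2\leq C$, which completes the proof.
\end{proof}

Theorem \ref{main2} follows from Proposition \ref{scalar} and Lemmas \ref{basic} and \ref{schwarz}.

\begin{corollary}\label{uniform}
In the setting of Theorem \ref{main1}, $|\nabla u|+|\sR|$ is bounded on $U\times[t_0,\infty)$.
\end{corollary}

\begin{proof}
We may assume $t_0\leq1$. By Lemma \ref{c0}, $u$ is bounded for $t\geq t_0/4$. For any $a\geq t_0/4$, consider on $U\times[a,a+1]$
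$$Z=(t-a)\log(1+\tr_\omega\chi)-(C_\chi+1)u .$$
By (\ref{chernlu}) and (\ref{ueq}), $\Box Z\leq C$ and $Z(\cdot,a)\leq C$ with $C$ independent of $a$. By Lemma \ref{schwarz}, $Z$ is bounded, so Lemma \ref{mp} applies. It follows that $\tr_\omega\chi$ is bounded on $U\times[t_0/2,\infty)$. Now apply Proposition \ref{scalar} with $\tau=t_0/4$. The lower bound for $\sR$ is in Lemma \ref{basic}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Diameter estimate}

We use the Sobolev inequality of Guo-Phong-Song-Sturm \cite{GPSS2}, in the form without a lower bound on the density given in \cite{GT}.

\begin{lemma}\label{sobolev}
Given $p>1$ and $N>0$, there are $q>1$ and $C>0$ with the following property. Let $\omega$ be a K\"ahler metric on $Y$ and let $V=\int_Y\omega^n$. Suppose that $\int_Y\omega\wedge\omega_Y^{n-1}\leq N$ and that $V^{-1}\omega^n/dV$ has $L^p(dV)$ norm at most $N$. Then for all smooth $h$,
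$$\Big(\frac1V\int|h|^{2q}\omega^n\Big)^{1/q}\leq\frac CV\int\left(|\nabla h|^2+h^2\right)\omega^n .$$
\end{lemma}

\begin{proposition}\label{diameter}
In the setting of Theorem \ref{main1}, $\diam(U,\omega(t))$ is bounded for $t\geq t_0$.
\end{proposition}

\begin{proof}
Fix $t\geq t_0$. By Lemma \ref{basic} and dominated convergence, the normalized densities of the approximating metrics of Lemma \ref{exist} converge in $L^p$ to that of $\omega(t)$. By Lemma \ref{c0}, the $L^p$ norm of this limit is bounded independently of $t$. Their classes are bounded as well. So the inequality of Lemma \ref{sobolev} holds for $\omega(t)$ and $h\in C_c^\infty(U)$, with constants independent of $t$. By Lemma \ref{hardy}, it holds on $W^{1,2}$.

Let $d_t$ be the length distance of $(U,\omega(t))$ and let $x\in U$. Let $v(r)$ be the volume of $B_{d_t}(x,r)$ divided by the volume of $U$. For $r\leq1$, the test function $h=\max(r-d_t(x,\cdot),0)$ gives
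$$v(r)\geq c\,r^2v(r/2)^{1/q}.$$
As $x$ is a smooth point, $v(2^{-i})^{q^{-i}}\to1$. Iteration therefore yields $v(1)\geq c'$, with $c'>0$ independent of $x$ and $t$. Thus $U$ contains at most $1/c'$ disjoint unit balls. Since $U$ is connected, its diameter is uniformly bounded.
\end{proof}

Corollary \ref{uniform} and Proposition \ref{diameter} together prove Theorem \ref{main1}.

\begin{thebibliography}{99}

\bibitem{BB} Berman, R. and Berndtsson, B. {\em Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017), 1165--1196

\bibitem{BBEGZ} Berman, R., Boucksom, S., Eyssidieux, P., Guedj, V. and Zeriahi, A. {\em K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019), 27--89

\bibitem{Be} Berndtsson, B. {\em A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. 200 (2015), 149--200

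\bibitem{BG} Boucksom, S. and Guedj, V. {\em Regularizing properties of the K\"ahler-Ricci flow}, Lecture Notes in Math. 2086, Springer, 2013, 189--237

\bibitem{Ch} Chen, X.X. {\em The space of K\"ahler metrics}, J. Differential Geom. 56 (2000), 189--234

\bibitem{CLP} Chen, X.X., Li, L. and P\u{a}un, M. {\em Approximation of weak geodesics and subharmonicity of Mabuchi energy}, Ann. Fac. Sci. Toulouse Math. 25 (2016), 935--957

\bibitem{CC} Chen, Y., Chiu, S.-K., Hallgren, M., Sz\'ekelyhidi, G., T\^o, T.D. and Tosatti, V. {\em On K\"ahler-Einstein currents}, preprint, 2025

\bibitem{DP} Demailly, J.-P. and Pali, N. {\em Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010), 357--405

\bibitem{DGG} Di Nezza, E., Guedj, V. and Guenancia, H. {\em Families of singular K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023), 2697--2762

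\bibitem{DL} Di Nezza, E. and Lu, C.H. {\em Geodesic distance and Monge-Amp\`ere measures on contact sets}, Anal. Math. 48 (2022), 451--488

\bibitem{Di} Dinew, S. {\em An inequality for mixed Monge-Amp\`ere measures}, Math. Z. 262 (2009), 1--15

\bibitem{Ed} Edwards, G. {\em A scalar curvature bound along the conical K\"ahler-Ricci flow}, J. Geom. Anal. 28 (2018), 225--252

\bibitem{EGZ1} Eyssidieux, P., Guedj, V. and Zeriahi, A. {\em Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009), 607--639

\bibitem{EGZ2} Eyssidieux, P., Guedj, V. and Zeriahi, A. {\em Convergence of weak K\"ahler-Ricci flows on minimal models of positive Kodaira dimension}, Comm. Math. Phys. 357 (2018), 1179--1214

\bibitem{GLZ} Guedj, V., Lu, C.H. and Zeriahi, A. {\em Stability of solutions to complex Monge-Amp\`ere flows}, Ann. Inst. Fourier 68 (2018), 2819--2836

\bibitem{GT} Guedj, V. and T\^o, T.D. {\em K\"ahler families of Green's functions}, J. \'Ec. polytech. Math. 12 (2025)

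\bibitem{GZ} Guedj, V. and Zeriahi, A. {\em Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017

\bibitem{GPSS1} Guo, B., Phong, D.H., Song, J. and Sturm, J. {\em Diameter estimates in K\"ahler geometry}, arXiv:2209.09428

\bibitem{GPSS2} Guo, B., Phong, D.H., Song, J. and Sturm, J. {\em Sobolev inequalities on K\"ahler spaces}, arXiv:2311.00221

\bibitem{GS} Guo, B. and Song, J. {\em Nash entropy, Calabi energy and geometric regularization of singular K\"ahler metrics}, preprint, 2025

\bibitem{HLT} Hein, H.-J., Lee, M.-C. and Tosatti, V. {\em Collapsing immortal K\"ahler-Ricci flows}, Forum Math. Pi 13 (2025)

\bibitem{JS} Jian, W. and Song, J. {\em Diameter and Ricci curvature estimates for long-time solutions of the K\"ahler-Ricci flow}, arXiv:2101.04277

\bibitem{LTZ} Lee, M.-C., Tosatti, V. and Zhang, J. {\em Gromov-Hausdorff limits of immortal K\"ahler-Ricci flows}, arXiv:2602.19913

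\bibitem{OAI} OpenAI, {\em Log abundance in characteristic zero}, preprint, September 2026, github.com/openai/math

\bibitem{PTT} Pan, C.-M., T\^o, T.D. and Trusiani, A. {\em Singular cscK metrics on smoothable varieties}, preprint, 2023

\bibitem{Pa} P\u{a}un, M. {\em Regularity properties of the degenerate Monge-Amp\`ere equations on compact K\"ahler manifolds}, Chin. Ann. Math. Ser. B 29 (2008), 623--630

\bibitem{RW} Ross, J. and Witt Nystr\"om, D. {\em Analytic test configurations and geodesic rays}, J. Symplectic Geom. 12 (2014), 125--169

\bibitem{Sa} Savin, O. {\em Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007), 557--578

\bibitem{ST1} Song, J. and Tian, G. {\em The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017), 519--595

\bibitem{ST2} Song, J. and Tian, G. {\em Bounding scalar curvature for global solutions of the K\"ahler-Ricci flow}, Amer. J. Math. 138 (2016), 683--695

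\bibitem{Sz} Sz\'ekelyhidi, G. {\em Singular K\"ahler-Einstein metrics and RCD spaces}, preprint, 2024

\bibitem{ZZ} Zhang, L. and Zhang, Z.L. {\em Convergence of scalar curvature of long time K\"ahler-Ricci flow on K\"ahler manifold}, arXiv:2606.17402

\bibitem{Zh} Zhang, Z. {\em Scalar curvature bound for K\"ahler-Ricci flows over minimal manifolds of general type}, Int. Math. Res. Not. 2009, 3901--3912

\end{thebibliography}
\end{document}
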